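\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\ngl}{O(n^{-\infty})}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hess}{Hess}

\title{\bf Asymptotics of Multivariate Algebraic and D-Finite\\ Generating Functions in Every Direction}
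\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the coefficients of a D-finite power series in any number of variables have a complete asymptotic expansion in every real direction. Outside an algebraic hypersurface of directions, the expansion is uniform in cones. For algebraic functions and for complex powers $H^{-\beta}$ of polynomials, the exponential factors in the uniform expansion come from critical points of the singular variety. Greenwood (2018) found the leading term for $H^{-\beta}$ in two variables at smooth, nondegenerate, strictly minimal critical points, and later work has also relied on hypotheses about the geometry of the critical points. No such hypothesis is needed here. For $H^{-\beta}$, the contribution of a smooth critical point to the uniform expansion is explicit up to one constant, whether or not the point is minimal. The proof combines a formal normal form for commuting recurrences with a perturbation argument on the lattice.
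\end{abstract}

\section{Introduction}

In one variable, the shape of the coefficient asymptotics of an algebraic generating function is known in advance. Singularity analysis \cite{FO90} gives a finite sum of exponentials, each multiplied by a series in fractional powers of the index. In several variables, the available theorems come with geometric hypotheses. Greenwood \cite{Gre18} computed the leading term of the coefficients of $H(z_1,z_2)^{-\beta}$ as the index tends to infinity at bounded distance from a ray, provided that the ray is governed by smooth, nondegenerate, strictly minimal critical points. He proposed three extensions: complete expansions, more variables, and algebraic functions that are not of the form $H^{-\beta}$.

In this paper, we show that complete expansions exist for all algebraic functions, in any number of variables and in every real direction. The singular variety may have arbitrary singularities. The critical points may be degenerate, non-isolated or non-minimal, and there may be critical points at infinity. The theorem holds for all D-finite series, even divergent ones. It also includes a lower bound, which guarantees that the expansion has the true exponential order of the coefficients. The theorem does not say which critical points contribute, or with what constants. That is a connection problem, which we settle only at strictly minimal points.

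Section \ref{history} reviews earlier work. In Section \ref{results}, we state the main result (Theorem \ref{main}) and the explicit formulae for $H^{-\beta}$. These are proved in Sections \ref{setup} through \ref{algebraic}, and Section \ref{examples} contains examples.

\section{Historical Background}\label{history}

Our results belong to analytic combinatorics, while the methods come from the theory of linear recurrences. We describe the closest work in both subjects.

\subsection{Rational Generating Functions}

The program of Pemantle and Wilson, presented in \cite{PWM24}, deforms the torus in the Cauchy integral until it is caught on critical points of the pole variety. Raichev and Wilson \cite{RW08} gave complete expansions at smooth minimal points. DeVries, van der Hoeven, and Pemantle \cite{DHP11} removed minimality for smooth curves.

The most general result is that of Baryshnikov, Melczer, and Pemantle \cite{BMP22}. If there are no stationary points at infinity, as is true in generic directions, the Cauchy integral splits into integrals localized near critical points. These authors note that their tools can weaken the hypotheses of \cite{Gre18}. They also note that the local integrals have been evaluated only for special types of singular points. Non-minimal points can dominate even when a minimal critical point exists \cite{BMP19}.

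\subsection{Algebraic and Logarithmic Singularities}

Gao and Richmond \cite{GR92} treated certain multivariate algebraic singularities by univariate methods, and Baryshnikov and Pemantle \cite{BP11} allowed real powers at quadratic cone points. After \cite{Gre18}, Greenwood, Melczer, Ruza, and Wilson \cite{GMRW22} embedded algebraic series into rational series in more variables, and Baryshnikov, Jin, and Pemantle \cite{BJP24} integrated directly over the variety defining an algebraic function. Chen \cite{Che22} proved a transfer theorem for functions analytic in a product of $\Delta$-domains. Greenwood and Larson \cite{GL24} added logarithmic factors to the bivariate theorem, and pointed out the lack of a general approach to D-finite functions. Each of these results restricts the position or the type of the dominant singularities.

\subsection{Linear Recurrences}

In one variable, solutions of recurrences with polynomial coefficients are described by the Birkhoff--Trjitzinsky theorem \cite{BT33}; see also \cite{PS97}. Together with Lipshitz's closure theorems \cite{Lip89}, this handles D-finite series along a \emph{rational} ray. That case of Theorem \ref{main} is therefore known. It says nothing about irrational directions, or about uniformity in the direction.

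Difference systems in several variables attached to integrals of complex powers were studied by Aomoto \cite{Aom75} and by Loeser and Sabbah \cite{LS91}. Praagman \cite{Pra84} studied formal decompositions of commuting difference operators. Two further results are close to steps in our proof. Sabbah \cite{Sab92} showed that the poles of a holonomic difference system can be confined to hyperplanes of rational slope. Sch\"afke and Singer \cite{SS19} showed that a consistent system for two incommensurable shifts of one variable is equivalent to a constant one. Lemmas \ref{finite} and \ref{dense} are the versions of these facts that we need, and we prove both.

\section{Main Result: Complete Expansions in Every Direction}\label{results}

Let $F(z)=\sum_{r\in\mathbb{N}^d}a_rz^r$ be a formal power series over $\C$, and put $a_r=0$ for all other $r\in\Z^d$. The series is \emph{D-finite} if its partial derivatives of all orders span a finite-dimensional space over $\C(z)$. A \emph{direction} is a vector $\xi\in\R^d$ with $\xi_1=1$; any nonzero vector in $\R_{\geq0}^d$ has this form after scaling and permuting coordinates. A prime deletes the first coordinate of a vector, and we write
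\[
n=r_1,\qquad u=r'-n\xi',\qquad x=r'/n .
\]
Thus $u$ is bounded exactly when $r=n\xi+O(1)$, which is the regime of \cite{Gre18}.

A \emph{term} is a formal expression $e^{\Phi}y$. For some integer $q\geq1$ and some $\mu\in\Q^d$, its \emph{phase} is
\[
\Phi=(\mu\cdot r)\log n-r\cdot\log p+g,\qquad g=\sum_{0<m<q}g_m\,n^{m/q},
\]
and its \emph{amplitude} $y$ is a finite sum of formal series
\[
n^{\alpha}(\log n)^{\ell}\sum_{m\geq0}y_m\,n^{-m/q},\qquad \alpha\in\C,\ \ \ell\in\mathbb{N}.
\]
In a \emph{ray term}, $p\in(\C^*)^d$ and the $g_m$ are constants, and the $y_m$ are polynomials in $u$. In a \emph{cone term}, $p$, $g_m$, and $y_m$ are holomorphic functions of $x$ on a common ball around $\xi'$, and $p$ and the $g_m$ are algebraic.

Given finitely many terms with nonzero amplitudes, let $E(r)=\max_k|e^{\Phi_k(r)}|$. We write $a_r\sim\sum_ke^{\Phi_k}y_k$ if, for every $N$, discarding the powers of $n$ in the $y_k$ whose exponents have real part less than $-N$ leaves an error $O(n^{-N}E(r))$. An empty sum means that $a_r=0$ for large $n$. The expansion is \emph{sharp} if there is a constant $C$ such that, for large $n$,
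\begin{equation}\label{sharp}
E(r)\leq n^C\max_{|s|\leq C}|a_{r+s}| .
\end{equation}
When $r$ is restricted to a coset of a lattice, $s$ is restricted to that lattice.

Call $F$ \emph{Fuchsian} if it is an entry of a vector $f$ of power series solving an integrable system $\partial f/\partial z_j=\Omega_jf$ that has rational coefficients and regular singularities, including at infinity \cite[Chapter 5]{HTT08}. Algebraic series are Fuchsian. So are $H^{-\beta}$ and $\log H$ for polynomials $H$ with $H(0)\neq0$, and so are sums and products of Fuchsian series. Let $\cV\subset(\C^*)^d$ be the set of poles of the $\Omega_j$; for $H^{-\beta}$, this is the zero set of $H$. Fix an algebraic Whitney stratification of $\cV$. A point $p\in\cV$ is \emph{critical} in the direction $\xi$ if $\sum_j\xi_j\,\D z_j/z_j$ vanishes on the tangent space at $p$ of its stratum.

\begin{theorem}\label{main}
Let $F$ be a D-finite power series in $d\geq1$ variables.
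\begin{enumerate}
\item[(a)] Let $\xi$ be any direction, and let $\Lambda$ be the lattice of integer points in the smallest rational subspace containing $\xi$. On each coset of $\Lambda$, the coefficients $a_r$ have a sharp expansion in ray terms, valid uniformly as $n\to\infty$ with $u$ bounded.
\item[(b)] There is a nonzero polynomial $\Delta$, depending only on $F$, with the following property. If $\Delta(\xi')\neq0$, then $a_r$ has a sharp expansion in cone terms, valid uniformly as $n\to\infty$ with $x$ in a neighborhood of $\xi'$.
\item[(c)] If $F$ is Fuchsian, these expansions can be taken with every $\mu$ and every $g$ equal to zero, so that
\[
a_r\sim\sum_k p_k^{-r}\,y_k .
\]
In (b), each $p_k(x)$ is critical in the direction $(1,x)$. In (a), each $p_k$ is critical in the direction $\xi$ if $\Lambda=\Z^d$. If $F$ is algebraic, all exponents $\alpha$ are rational.
\end{enumerate}
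\end{theorem}

A bounded range of $u$ meets only finitely many cosets of $\Lambda$, and there is just one coset when the coordinates of $\xi$ are linearly independent over $\Q$. Section \ref{examples} shows that the cosets in (a) and the polynomial in (b) are both needed. By sharpness, a Fuchsian series obeys a dichotomy wherever $\Delta\neq0$: either its coefficients eventually vanish in a cone, or their exponential growth rate is exactly that of a critical point.

For $H^{-\beta}$ the terms can be made explicit. Suppose that $p\in(\C^*)^d$, that $H(p)=0$, and that $(p_jH_{z_j}(p))_j$ is a nonzero multiple of $\xi$. We then call $p$ a \emph{smooth} critical point. In the coordinates $w=\log z$, the zero set of $H$ near $p$ is a graph $w_1=\psi(w')$, and $p$ is \emph{nondegenerate} if $\det\Hess\psi\neq0$ there. In that case $p$ moves holomorphically with the direction. For $\beta\in\C\setminus\Z_{\leq0}$, the local saddle point integral in Equation \eqref{local} below has an expansion
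\begin{equation}\label{Ip}
I_p=\frac{p^{-r}\,n^{\beta-\frac{d+1}{2}}\,\bigl(-p_1H_{z_1}(p)\bigr)^{-\beta}}{\Gamma(\beta)\sqrt{\det(-2\pi\Hess\psi)}}\Bigl(1+\sum_{m\geq1}y_m(x)\,n^{-m}\Bigr),\qquad p=p(x).
\end{equation}

\begin{corollary}\label{smooth}
Let $F=H^{-\beta}$, where $H$ is a polynomial, $H(0)\neq0$, and $\beta\in\C\setminus\Z_{\leq0}$. Suppose $\Delta(\xi')\neq0$. If a term in Theorem \ref{main}(b) has $\nabla H(p(\xi'))\neq0$, then $p(\xi')$ is nondegenerate and the term is a constant multiple of $I_p$. In particular, if $\nabla H$ does not vanish on $\cV$, there is a sharp expansion
\[
[z^r]H(z)^{-\beta}\sim\sum_p\kappa_p\,I_p ,
\]
uniform for $x$ near $\xi'$, in which $p$ runs over a finite set of critical points and the $\kappa_p$ are nonzero constants.
\end{corollary}

At strictly minimal points, the constants equal $1$ for the natural branches, and $H$ need not be a polynomial.

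\begin{proposition}\label{minimal}
Let $\beta\in\C\setminus\Z_{\leq0}$, and let $H$ be holomorphic near a closed polydisc $\{|z_j|\leq\rho_j\}$. Suppose that $H$ has finitely many zeroes in the polydisc, that they lie on the torus $\{|z_j|=\rho_j\}$, and that they are smooth nondegenerate critical points in the direction $\xi$. Then $[z^r]H^{-\beta}\sim\sum_pI_p$ for $r=n\xi+O(1)$, summed over these zeroes. Here $(-p_1H_{z_1}(p))^{-\beta}$ is the limit of $\epsilon^\beta H(e^{-\epsilon}p_1,p')^{-\beta}$ as $\epsilon\downarrow0$, and the square root is the product of the principal roots of the eigenvalues.
\end{proposition}

For $d=2$, the leading term is Greenwood's formula \cite[Theorem 1]{Gre18}, since $\Hess\psi$ equals $q^2M$ in his notation. He announced an extension to more variables (see \cite{Mel17}). Proposition \ref{minimal} uses only standard methods, and we include it to identify the constants.

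\section{Proof Set-Up}\label{setup}

We work with the recurrences satisfied by $a_r$, rather than with the Cauchy integral. The proof has four steps.
\begin{enumerate}
\item In this section, we reduce part (a) to directions with rationally independent coordinates, and find a finite system of recurrences that has no poles far out near such a ray.
\item In Section \ref{formal}, we solve the system formally, treating rays and cones together.
\item In Section \ref{analytic}, we show that the formal solutions describe the actual coefficients. This proves (a) and (b).
\item In Section \ref{algebraic}, we determine which formal solutions a Fuchsian series can have. This proves (c) and the explicit formulae.
\end{enumerate}

\subsection{Holonomic Arrays}

For an array $f:\Z^d\to\C$, write $(\tau^sf)_r=f_{r+s}$ and $\tau_j=\tau^{e_j}$. Let $\cD$ be the algebra generated by the $r_j$ and $\tau_j^{\pm1}$. On generating functions, $\tau_j^{-1}$ acts as $z_j$ and $r_j$ acts as $z_j\partial/\partial z_j$, so $\cD$ is also the ring of algebraic differential operators on $(\C^*)^d$. Let $\cD_m$ be the span of the $r^\gamma\tau^s$ with $|\gamma|\leq m$ and all $|s_j|\leq m$. An array $a$ is \emph{holonomic} if $\dim\cD_ma=O(m^d)$. The following facts are standard.

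\begin{lemma}\label{holonomic}
The coefficients of a D-finite series form a holonomic array. The restriction of a holonomic array to $\{r_d=0\}$ is holonomic.
\end{lemma}

\begin{proof}
Let $f_1,\dots,f_N$ be a basis of the span of the derivatives of $F$, with $f_1=F$, and let $Q$ be a common denominator for the coordinates of their first derivatives. Every element of $\cD_mF$ is $(z_1\cdots z_dQ)^{-m}\sum_iQ_if_i$, with polynomials $Q_i$ of degree $O(m)$. This proves the first claim.

For the second, let $f_1,\dots,f_N\in\cD_ma$ have linearly independent restrictions. For $0\leq k\leq m$, the array $r_d(r_d-1)\cdots(r_d-k+1)\tau_d^{-k}f_i$ vanishes for $0\leq r_d<k$, and for $r_d=k$ it is $k!$ times the restriction of $f_i$. These $(m+1)N$ elements of $\cD_{2m}a$ are therefore independent, so $N=O(m^{d-1})$.
\end{proof}

\subsection{A Convenient Choice of Coordinates}\label{coordinates}

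Translations and $GL_d(\Z)$ preserve holonomicity. By Lemma \ref{holonomic}, the restriction of $a$ to a coset of $\Lambda$ is thus a holonomic array, once we choose a basis of $\Lambda$. In this basis the coordinates of $\xi$ are rationally independent, and we may assume that the first is positive.

The new variables $\tilde n,\tilde u$ have the form $\tilde n=cn+\ell(u)$, with $c>0$ and with $\ell$ and $\tilde u$ affine in $u$. Expanding $\log\tilde n$ and the powers of $\tilde n$ about $cn$ turns a ray term in the new variables into one in the old. Indeed, the part of the phase that is affine in $r$ is absorbed into $p^{-r}$ and a constant, while constant multiples of $\log n$ and negative powers of $n$ are absorbed into the amplitude. This preserves sharpness, as well as the conditions $\mu=0$, $g=0$, $\alpha\in\Q$ of part (c).

So it suffices to treat a holonomic array $a$ in two cases: the \emph{ray case}, which is part (a) with $\xi_1,\dots,\xi_d$ rationally independent, and the \emph{cone case}, which is part (b) with $d\geq2$. (For $d=1$ the two parts agree.) We put $\cM=\cD a$.

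\subsection{A Finite System of Recurrences}

Let $R$ be obtained from $\C[r]$ by inverting all $\ell\cdot r+c$ with $\ell\in\Z^d\setminus\{0\}$ and $c\in\C$. The next proof combines the usual construction of $b$-functions \cite[Section 5.1]{SST00} with a compactness argument of Bieri and Strebel \cite{BS80}.

\begin{lemma}\label{finite}
The $R$-module $R\otimes_{\C[r]}\cM$ is generated by finitely many shifts of $a$.
\end{lemma}

\begin{proof}
We claim that for each unit vector $\nu\in\R^d$ there is a relation
\begin{equation}\label{halfspace}
b(\ell\cdot r)\,a=\sum_{s\in S_\nu}c_s(r)\,\tau^sa,
\end{equation}
where $b\neq0$ and the $c_s$ are polynomials, $\ell\in\Z^d\setminus\{0\}$, and $\nu\cdot s>0$ on the finite set $S_\nu$. Choose integer coordinates in which $\nu^\perp\cap\Z^d=\Z^e\times\{0\}$, with $e<d$. Give $r^\gamma\tau^s$ the weight $\nu\cdot s$, and let $J$ be the graded left ideal spanned by the lowest-weight parts of the operators that kill $a$. Passing to lowest-weight parts preserves the dimension of a subspace of $\cD_m$, so the image of $\cD_m$ in $\cD/J$ has dimension $O(m^d)$.

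Suppose $J\cap\C[r_d]=0$. Bernstein's inequality \cite[Chapter 9]{Cou95} says that a nonzero module over the $e$-th Weyl algebra, over any field of characteristic zero, has growth of order at least $m^e$. Apply it over $\C(r_d)$, to the algebra generated by $\tau_j^{-1}$ and $\tau_jr_j$ for $j\leq e$. We obtain at least $cm^e$ elements of weight zero in the image of $\cD_m$ that are independent over $\C[r_d]$. Multiply them by $1,r_d,\dots,r_d^m$, and then by the $\tau^s\in\cD_m$ with $s\in\{0\}\times\Z^{d-e}$, which have distinct weights. This gives at least $cm^{d+1}$ independent elements in the image of $\cD_{2m}$, a contradiction. Hence some $b(r_d)\neq0$ is a lowest-weight part, which proves the claim.

By compactness of the sphere, there are finitely many sets $S_\nu$ and a $\delta>0$ such that every unit vector has inner product at least $\delta$ with all elements of one of them. Apply this to $-s_0/|s_0|$, where $s_0\in\Z^d$ is large. On the corresponding set, $|s_0+s|^2\leq|s_0|^2-2\delta|s_0|+O(1)<|s_0|^2$. Shifting Equation \eqref{halfspace} by $s_0$ therefore expresses $\tau^{s_0}a$ over $R$ in terms of shorter shifts. Induction on $|s_0|^2$ completes the proof.
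\end{proof}

\section{Reducing to a Normal Form}\label{formal}

Let $t=n^{-1/q}$. Let $B=\C[u]$ in the ray case, and let $B$ be a finite field extension of $\C(x)$ in the cone case. Put $\cA=B((t))$, and let $\deg$ denote the degree in $n$. The derivations $\partial_j=\partial/\partial r_j$ and the shifts $\tau_j=\exp\partial_j$ act on $\cA$ and preserve each $t^mB[[t]]$. On each quotient $t^mB[[t]]/t^{m+1}B[[t]]\cong B$, the shifts act by translating $u$ in the ray case, and trivially in the cone case. We may replace $q$ by a multiple, and in the cone case $B$ by a finite extension. We call this \emph{extending scalars}.

A \emph{shift module} over $\cA$ or $\C[u]$ is a finitely generated module with $d$ commuting bijections, the $j$-th being $\tau_j$-semilinear. A \emph{lattice} in a module over $\cA$ is a finitely generated $B[[t]]$-submodule that spans it. In both cases $R\subset\cA$; in the ray case, this is because $\ell\cdot r=(\ell\cdot\xi)n+\ell'\cdot u$ with $\ell\cdot\xi\neq0$. So $\cA\otimes_{\C[r]}\cM$ is a shift module, by Lemma \ref{finite}.

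\begin{proposition}\label{normal}
After extending scalars, every shift module $M$ over $\cA$ has a basis, written as a column $\bb$, such that
\[
\tau_j\bb=D_j\bb,\qquad D_j=\Psi(r+e_j)\Psi(r)^{-1},\qquad \Psi=\diag_k\bigl(e^{\Phi_k}W_k\,n^{C_k}\bigr).
\]
The $\Phi_k$ are phases with distinct data $(\mu,p,g)$, and the $C_k$ are constant matrices. In the ray case $W_k=I$. In the cone case, $W_k(x)$ is a fundamental matrix of an integrable linear differential system with coefficients in $B$.
\end{proposition}

We begin with two observations. First, shift modules are torsion-free. Taking finite differences shows that a nonzero shift-stable ideal of $\C[u]$ contains $1$. Passing to leading coefficients gives the same for $\cA$, and the annihilator of the torsion submodule is such an ideal.

Second, the determinants $f_j$ of commuting semilinear bijections satisfy $\tau_i(f_j)/f_j=\tau_j(f_i)/f_i$. Suppose that $f_j$ is a series of homogeneous functions of $r$ of decreasing degrees, with leading part $f_j^0$. Comparing the parts of degree $-1$ gives
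\begin{equation}\label{closed}
\partial_i\log f_j^0=\partial_j\log f_i^0 .
\end{equation}

\subsection{Separating the Factorial Growth}

\begin{lemma}\label{slopes}
After extending scalars, $M$ is a direct sum of shift modules $M_\mu$, with $\mu\in\frac1q\Z^d$, such that $M_\mu$ has a lattice $L$ with $\tau_jL=n^{\mu_j}L$ for all $j$.
\end{lemma}

\begin{proof}
Let $K=\operatorname{Frac}(B)((t))$ and $V=K\otimes M$, and measure degrees in $V$ in a fixed basis. We use the slope decomposition over a complete discretely valued field with an isometric automorphism \cite[Section 14.4]{Ked10}. It says that $V$ is a direct sum of $\tau_j$-stable subspaces, indexed by rational numbers $c$, on which $\deg\tau_j^mv=\deg v+mc+O(1)$ uniformly in $m\in\Z$ and $v\neq0$. This growth property characterizes the subspaces, so the other shifts preserve them. Taking each $j$ in turn gives $V=\bigoplus V_\mu$, where the operators $n^{-\mu\cdot s}\tau^s$ are uniformly bounded on $V_\mu$. The sum of the images of any lattice under these operators is a lattice $\cL_\mu\subset V_\mu$ over $\operatorname{Frac}(B)[[t]]$ with $\tau_j\cL_\mu=n^{\mu_j}\cL_\mu$. This settles the cone case, where $V=M$.

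In the ray case, put $\cL=\bigoplus\cL_\mu$ and $L=M\cap\cL$. Since $M$ is torsion-free, it embeds in a free $\cA$-module of the same rank. As $B[[t]]$ is Noetherian, $L$ is a lattice. Also, $\bar L=L/tL$ embeds in $\cL/t\cL$, and it spans this space over $\C(u)$, as one sees by truncating series and clearing denominators. If only one $\mu$ occurs, we are done.

Otherwise, choose $s\in\Z^d$ such that $\mu\cdot s$ is maximized by a unique $\mu$, and let $\sigma=n^{-\mu\cdot s}\tau^s$ for this $\mu$. On $\cL/t\cL$, the operator $\sigma$ is bijective on $\bar V=\cL_\mu/t\cL_\mu$ and zero on the other summands. The module $P=\sigma\bar L$ spans $\bar V$, and $\sigma P\subset P$. We claim that $\sigma P=P$.

Fix a basis of $\bar V$ inside $P$, and let $f_j\in\C(u)$ be the determinant of $n^{-\mu_j}\tau_j$ on $\bar V$. Let $m_j\in\Z$ be its total degree in $u$. By Euler's identity and Equation \eqref{closed},
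\[
\sum_j\xi_jm_j=\sum_{i,j}\xi_jr_i\,\partial_i\log f_j^0=\sum_ir_i\Bigl(\sum_j\xi_j\partial_j\Bigr)\log f_i^0=0,
\]
because $\sum_j\xi_j\partial_j$ kills $u$. So all $m_j$ vanish, and the determinant $f$ of $\sigma$ has total degree zero. Let $h\in\C(u)$ be the greatest common divisor of the determinants of all tuples from $P$. The corresponding divisor for $\sigma P$ is $f\tau^s(h)$. Thus $f\tau^s(h)/h$ is a polynomial of degree zero, and every $\sigma^{-m}P$ has the same divisor $h$. By Cramer's rule, all elements of the increasing chain $\sigma^{-m}P$ have coordinates in $h\C[u]$. The chain therefore stabilizes, which proves the claim.

It follows that $\bar L=P\oplus\ker\sigma$. Now, a $\C[\sigma]$-module is the direct sum of a part where $\sigma$ is bijective and a part where it is nilpotent exactly when the map to its localization at $\sigma$ is onto, with kernel killed by a power of $\sigma$. This property passes to extensions, so each $L/t^mL$ has it. The two parts are the image and kernel of a high power of $\sigma$, so they are $B[[t]]$-submodules. In the limit, $L=L_1\oplus L_2$, with $\sigma L_1=L_1$ and $\sigma^m\to0$ on $L_2$. The growth property forces $L_1\subset V_\mu$ and $L_2\subset\bigoplus_{\nu\neq\mu}V_\nu$. Hence $M$ is the direct sum of its intersections with these two spaces, and we finish by induction on the rank.
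\end{proof}

\subsection{Separating the Exponential Growth}

In the ray case, we need a substitute for simultaneous triangularization of commuting matrices.

\begin{lemma}\label{dense}
In the ray case, let $P$ be a shift module over $\C[u]$, with operators $\sigma_j$. Then $P$ is a direct sum of free shift modules $P_\lambda$, with $\lambda\in(\C^*)^d$, such that in some basis of $P_\lambda$ each $\sigma_j$ is lower triangular with all diagonal entries equal to $\lambda_j$.
\end{lemma}

\begin{proof}
We first find a joint eigenvector when $P\neq0$. Let $Z=\C[\sigma_1^{\pm1},\dots,\sigma_d^{\pm1}]$, and choose $v\neq0$ whose annihilator $\mathfrak p\subset Z$ is prime. In terms of fixed generators of $P$, the coefficients of $\sigma^sv$ have degree $O(|s|+1)$. Thus
\begin{equation}\label{growth}
\dim\operatorname{span}\{u^\gamma\sigma^sv:|\gamma|,|s|\leq m\}=O(m^{d-1}).
\end{equation}
For $f\in Z$ we have $fu_j-u_jf=X_jf$, where $X_j=\sigma_j\partial_{\sigma_j}-\xi_j\sigma_1\partial_{\sigma_1}$. The vector fields $X_2,\dots,X_d$ span the kernel of $\omega=\sum_j\xi_j\,\D\sigma_j/\sigma_j$.

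Suppose that the variety $Y$ of $\mathfrak p$ has dimension $e\geq1$. On the smooth completion of any algebraic curve in $Y$, some $\sigma_j$ has a zero, and the residue $\sum_j\xi_j\operatorname{ord}\sigma_j$ of $\omega$ there is nonzero. So $\omega$ does not vanish on $Y$, and some $d-e$ of the $X_j$, say those with $j\in J$, give a basis of the normal space at a generic point of $Y$. Hence there are $f_j\in\mathfrak p$ and $h\notin\mathfrak p$ with $X_if_j\equiv h\delta_{ij}\pmod{\mathfrak p}$ for $i,j\in J$.

Consider a nontrivial relation $\sum_\gamma u^\gamma v_\gamma=0$, with $\gamma\in\mathbb{N}^J$ and $v_\gamma\in Zv$. Choose $\gamma$ with $v_\gamma\neq0$ and $|\gamma|$ maximal, and apply $\prod_jf_j^{\gamma_j}$. Derivatives of this product of order less than $|\gamma|$ lie in $\mathfrak p$, so the commutation rule gives $\gamma!\,h^{|\gamma|}v_\gamma=0$. This is impossible in $Zv\cong Z/\mathfrak p$. The sum of the $u^\gamma Zv$ is therefore direct, and its growth is of order $m^{d-e}m^e$, contradicting Equation \eqref{growth}. So $e=0$, and $v$ is a joint eigenvector.

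The submodule $\C[u]v$ is free and stable. Induction on the rank gives a basis of $P$ in which the $\sigma_j$ are triangular with constant diagonals. Translations are locally unipotent on $\C[u]$, so $Z$ acts locally finitely, and $P$ is the direct sum of its generalized joint eigenspaces. These are $\C[u]$-submodules by the commutation rule, and we triangularize each one.
\end{proof}

\begin{lemma}\label{split}
Let $L$ be as in Lemma \ref{slopes}, and put $\sigma_j=n^{-\mu_j}\tau_j$. After extending scalars, $L$ is a direct sum of free modules $L_\lambda$, stable under the $\sigma_j^{\pm1}$, such that each $\sigma_j-\lambda_j$ is locally nilpotent on $L_\lambda/tL_\lambda$. Here the $\lambda_j$ are units of $B$.
\end{lemma}

\begin{proof}
The $\sigma_j$ commute up to scalar factors $1+O(t)$, so they commute on $L/tL$. There they have a block diagonal form, with triangular blocks indexed by the joint eigenvalues $\lambda$. This is Lemma \ref{dense} in the ray case, and linear algebra in the cone case. Lift this basis to a basis of $L$, and let $A_j$ be the matrix of $\sigma_j$.

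Fix $j$, and group the blocks according to the value of $\lambda_j$. For blocks $k,l$ in different groups and any $i$, consider the following map on matrices over $B$, where bars denote reduction modulo $t$:
\begin{equation}\label{sylvester}
X\longmapsto\bar\tau_j(X)\,\bar A_{j,l}-\bar\tau_i(\bar A_{j,k})\,X .
\end{equation}
It is bijective, with or without $\bar\tau_i$, because by triangularity this reduces to the bijectivity of $\lambda_{l,j}\bar\tau_j-\lambda_{k,j}$ on $B$. A change of basis by $I+t^mX$ adds $\bar\tau_j(X)\bar A_j-\bar A_jX$ to the coefficient of $t^m$ in $A_j$. So we can remove, order by order, all entries of $A_j$ joining different groups.

Now $\tau_i(A_j)A_i=(1+O(t))\,\tau_j(A_i)A_j$. If $A_i$ had nonzero entries joining two groups, their lowest coefficient would give a nonzero element in the kernel of a map \eqref{sylvester}. So every $\sigma_i$ respects the splitting. Repeating this for each $j$ proves the lemma.
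\end{proof}

\subsection{Taking Logarithms of the Shifts}

\begin{proof}[Proof of Proposition \ref{normal}]
We may assume that $M$ has a free lattice $L$ with a single $\mu$ and a single $\lambda$. We first find a phase $\Phi^0$ with $g=0$ such that
\[
\delta_j:=e^{\Phi^0(r+e_j)-\Phi^0(r)}\in n^{\mu_j}\lambda_j\,(1+tB[[t]]).
\]
In the ray case, take $p_1=e^{\mu\cdot\xi}/\lambda_1$ and $p_j=1/\lambda_j$ for $j\geq2$. In the cone case, take $p_j=e^{\mu_j}/\lambda_j$. Equation \eqref{closed} shows that $\partial_i\log(n^{\mu_j}\lambda_j)$ is symmetric in $i$ and $j$, so Euler's identity gives
\begin{equation}\label{gradient}
\partial_j\Phi^0=\mu_j\log n+\log\lambda_j(x),
\end{equation}
as required. Replace $\tau_j$ on $M$ by $\delta_j^{-1}\tau_j$. The new operators commute, and are locally unipotent on every $t^mL/t^{m+k}L$. Hence the series $\nabla_j=\log\tau_j$ converge $t$-adically on each element of $M$, and they commute. They satisfy $\nabla_j(fv)=(\partial_jf)v+f\nabla_jv$. To see this, note that modulo any $t^kL$, the identity $\tau_j^m(fv)=\tau_j^m(f)\tau_j^m(v)$ is polynomial in $m$, and differentiate at $m=0$.

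We now use the Hukuhara--Turrittin--Levelt theorem \cite{Lev75}. Let $\mathbb F$ be a field of characteristic zero, and let $\Theta$ be a connection over $\theta=n\partial_n$ on a finite-dimensional $\mathbb F((t))$-space. After extending $\mathbb F$ finitely and increasing $q$, there is a basis in which $\Theta$ has the matrix $\theta G+C$, where $G=\diag_k(g_kI)$ and $C=\diag_k(C_k)$. The $g_k\in t^{-1}\mathbb F[t^{-1}]$ are distinct, the $C_k$ have entries in $\mathbb F$, and no two eigenvalues of $C_k$ differ by a nonzero element of $\frac1q\Z$.

In the ray case, $\partial_j=\partial/\partial u_j$ for $j\geq2$. The operator $\Pi=\sum_\gamma(-u)^\gamma\nabla^\gamma/\gamma!$, formed from $\nabla_2,\dots,\nabla_d$, projects $L$ onto their common kernel. Taylor's formula $v=\sum_\gamma u^\gamma\Pi(\nabla^\gamma v)/\gamma!$ gives $L/tL=\C[u]\otimes_\C\Pi(L/tL)$. Lifting a basis and applying $\Pi$, we obtain a basis of $L$ killed by $\nabla_2,\dots,\nabla_d$. By commutativity, the matrix of $\nabla_1$ in this basis is independent of $u$. Apply the theorem to $n\nabla_1$, with $\mathbb F=\C$, and put $\Psi_1=e^Gn^C$.

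In the cone case, we use the standard argument for integrable connections (compare \cite{EL82}). The operators $\Theta=\sum_jr_j\nabla_j$ and $n\nabla_j$, for $j\geq2$, commute, since they lift the coordinate fields $\theta$ and $\partial_{x_j}$. Apply the theorem to $\Theta$ with $\mathbb F=B$, and write the matrix of $n\nabla_j$ as $\partial_{x_j}G+T_j$. Commutativity gives
\[
\theta T_j-[\theta G+C,T_j]=\partial_{x_j}C .
\]
The off-diagonal blocks of $T_j$ vanish, since $\theta(g_k-g_l)$ has positive degree. In a diagonal block, the coefficient of $n^c$ for $c\neq0$ is killed by $c-\ad C_k$, so it vanishes too. Thus $T_j$ has entries in $B$, and $\partial_{x_j}C=[T_j,C]$. The system $\partial_{x_j}W=T_jW$ is integrable. For a block diagonal fundamental matrix $W$, the matrix $W^{-1}CW$ is constant. Rename it $C$, and put $\Psi_1=e^GWn^C$.

In both cases we have a basis with $\nabla_j\bb=(\partial_j\Psi_1)\Psi_1^{-1}\bb$, and hence $\nabla_j^m\bb=(\partial_j^m\Psi_1)\Psi_1^{-1}\bb$. These vectors tend to zero $t$-adically. So $\deg g_k<1$, since otherwise some $\partial_jg_k$ would have nonnegative degree and the leading term $(\partial_jg_k)^m$ would not tend to zero. Summing the exponential series gives $\tau_j\bb=\Psi_1(r+e_j)\Psi_1(r)^{-1}\bb$. We take $\Psi=e^{\Phi^0}\Psi_1$.
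\end{proof}

\section{From Formal Series to Asymptotics}\label{analytic}

Apply Proposition \ref{normal} to $M=\cA\otimes\cM$. If $M=0$, then $\C(r)\otimes\cM=0$, so the finitely generated module $R\otimes\cM$ is torsion. Its annihilator in $\C[r]$ is nonzero and shift-stable, and thus contains $1$. So a product of forms $\ell\cdot r+c$ kills $a$, and the empty expansion holds. From now on, assume $M\neq0$.

Let $\ba$ be a column of shifts of $a$, beginning with $a$ itself. In the ray case we choose it to generate $R\otimes\cM$, and in the cone case to be a basis of $\C(r)\otimes\cM$. Then $\tau_j\ba=M_j\ba$, where $M_j$ has entries in $R$ or in $\C(r)$, respectively. In $M$ we can write $\ba=P\bb$ and $\bb=S\ba$, with matrices $P,S$ over $\cA$.

\subsection{Controlling the Poles in the Cone Case}

The matrix $P$ has infinitely many coefficients in $B$, and we need them to be holomorphic on one ball. Call $B_0\subset B$ \emph{admissible} if it is the integral closure of some $\C[x,1/\Delta]$ and is unramified over that ring. Such rings are closed under differentiation, and any finite subset of $B$ lies in one.

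\begin{lemma}\label{poles}
In the cone case, all coefficients of $P$ and $P^{-1}$ lie in one admissible ring.
\end{lemma}

\begin{proof}
We have $\tau_j(P)D_j=M_jP$. Let $P_0$ be a truncation of $P$ at high order, and put $Q=P_0^{-1}P=I+O(t^{m_0})$. For $m_0$ large,
\begin{equation}\label{Qeq}
D_j^{-1}\tau_j(Q)D_j-Q=U_jQ,\qquad U_j:=D_j^{-1}\tau_j(P_0)^{-1}M_jP_0-I=O(n^{-2}).
\end{equation}
The series $P_0^{\pm1}$, $M_j$, and $D_j^{\pm1}$ are built from finitely many elements of $B$ by ring operations and differentiation. So their coefficients lie in one admissible $B_0$.

The $k$-th block of $D_j$ is $\delta_{j,k}(I+N_{j,k}/n+O(n^{-2}))$, where $\delta_{j,k}=e^{\Phi_k(r+e_j)-\Phi_k(r)}$ and $\sum_jr_jN_{j,k}/n=W_kC_kW_k^{-1}$. For $k\neq l$ there is a $j$ such that $\rho=\delta_{j,l}/\delta_{j,k}$ has $\deg(\rho-1)>-1$. This is clear if the pairs $(\mu,\lambda)$ differ. Otherwise, some $\partial_j(g_l-g_k)$ has degree greater than $-1$, by Euler's identity. Enlarge $B_0$ so that the leading coefficients of these series $\rho-1$ are units.

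Suppose that the image of $Q$ in $(B/B_0)((t))$ is nonzero, with leading term $Xt^m$, so that $m\geq m_0$. Reduce Equation \eqref{Qeq} modulo $B_0((t))$. Its right side is then $O(t^mn^{-2})$. For $k\neq l$, the $(k,l)$ block of the left side begins with $(\rho-1)X_{kl}t^m$, since $\deg(\rho/n)<\deg(\rho-1)$. Hence $X_{kl}=0$. In the $(k,k)$ block, take the terms of order $t^m/n$, multiply by $r_j$, and sum over $j$. The result is
\[
\bigl(m/q+\ad(W_kC_kW_k^{-1})\bigr)X_{kk}=0 .
\]
If $m_0$ was chosen large, this operator has a nonzero constant determinant, so $X_{kk}=0$. This contradiction shows that $Q$ has coefficients in $B_0$. The same then holds for $Q^{-1}$ and $P^{\pm1}$.
\end{proof}

Take $\Delta$ from this lemma. There is a nonzero polynomial in $r$ away from whose zeroes the $M_j(r)$ are defined and invertible and $\ba(r+e_j)=M_j(r)\ba(r)$. Multiply $\Delta$ by its top homogeneous part, evaluated at $(1,x)$. When $\Delta(\xi')\neq0$, we fix a branch of $B_0$ on a small ball around $\xi'$. All coefficients, phases, and matrices $W_k$ are then holomorphic on this ball.

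\subsection{An Approximate Recurrence}

Let $\cC$ be the ray through $\xi$ in the ray case, and the cone over a small closed real ball around $\xi'$ in the cone case. All estimates below hold as $n\to\infty$, uniformly for $r$ within any fixed distance of $\cC$. We write $\ngl$ for a quantity that is $O(n^{-N})$ for every $N$. By Borel's lemma, each of our formal series is the asymptotic expansion of a function of $r$, which we denote by a tilde.

Put $\Psi_0=\diag_k(e^{\Phi_k}n^{C_k})$, $W=\diag_k(W_k)$, and $Y(r)=W^{-1}\tilde S(r)\ba(r)$. We claim that
\begin{equation}\label{approx}
\begin{aligned}
\ba(r)&=\tilde P(r)WY(r)+\ngl|Y(r)|,\\
Y(r+e_j)&=\Psi_0(r+e_j)\Psi_0(r)^{-1}Y(r)+\ngl|Y(r)|.
\end{aligned}
\end{equation}
In the cone case, this follows from $S=P^{-1}$ and $\tau_j(S)M_j=D_jS$. It holds there for every solution of the system with matrices $M_j$, and not just for $\ba$.

In the ray case, suppose that $T\ba=0$ in $M$ for a matrix $T$ over $\cA$. The rows of $T$ are $\cA$-linear combinations of relations over $R$, and those relations hold numerically for large $n$. So $\tilde T(r)\ba(r)=\ngl|\ba(r)|$. Taking $T=I-PS$ shows that $|\ba|\leq n^{O(1)}|Y|$ and gives the first line of Equation \eqref{approx}. Taking $T=\tau_j(S)M_j-D_jS$ gives the second.

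Now write $Y=\Psi_0c$, and let $c_k(r)$ be the blocks of $c$. Put
\[
h_k=\re\Phi_k,\qquad \|c\|_r=\max_ke^{h_k(r)}|c_k(r)| .
\]
Then $|Y(r)|$ and $\|c\|_r$ agree up to factors $n^{O(1)}$. Since $\nabla h_k=O(\log n)$, Equation \eqref{approx} shows that the same is true of $\|c\|_r$ and $\|c\|_{r+e_j}$. Chaining unit steps, we find for bounded $s$ that
\begin{equation}\label{increment}
e^{h_k(r)}\,|c_k(r+s)-c_k(r)|=\ngl\|c\|_r .
\end{equation}

\subsection{Finding the Dominant Terms}

The next lemma is a lattice version of Levinson's argument for asymptotically diagonal systems (compare \cite{BL87}). Say that a set $K$ of blocks \emph{carries} $c$ if $e^{h_k}|c_k|=\ngl\|c\|_r$ for all $k\notin K$. If the empty set carries $c$, then $c$ vanishes for large $n$. We write $\partial_v=\sum_jv_j\partial_j$.

\begin{lemma}\label{levinson}
Suppose that $K$ carries $c$.
\begin{enumerate}
\item[(i)] Let $v\in\cC$ with $v_1=1$, and let $k\in K$. Suppose that $\partial_vh_k\geq\partial_vh_l$ on $\cC$ for large $n$ and all $l\in K$. Then there is a constant vector $c_k^*$, depending linearly on $c$, with
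$e^{h_k}|c_k-c_k^*|=\ngl\|c\|_r$. In particular, if $c_k^*=0$, then $K\setminus\{k\}$ carries $c$.
\item[(ii)] Suppose that $K=K_0\sqcup K_1$ with $K_0\neq\emptyset$. Suppose that on $\cC$, for large $n$, the $h_k$ with $k\in K_0$ all equal one of them, $h$, and that $\partial_{r/n}(h-h_l)\geq n^{\delta-1}$ for $l\in K_1$, where $\delta>0$. Then $Y=\Psi_0c^*+\ngl e^h$, where $c^*$ has the blocks $c_k^*$ for $k\in K_0$ and is zero elsewhere.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Given $r$, let $\bar r$ be the nearest point of $\cC$. The points $\bar r^m=\bar r+mv$ lie in $\cC$. Put $r^0=r$, and let $r^m$ be a lattice point nearest to $\bar r^m$ for $m\geq1$. Define
\[
A_m=\max_{l\in K}e^{(h_l-h_k)(\bar r^m)}\,|c_l(r^m)| .
\]
Up to factors $(n+m)^{O(1)}$, this is the value of $e^{-h_k}\|c\|$ at $r^m$. The exponential weights do not increase with $m$, so Equation \eqref{increment} gives
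\[
A_{m+1}\leq(1+\epsilon_m)A_m,\qquad |c_k(r^{m+1})-c_k(r^m)|\leq\epsilon_mA_m,\qquad\epsilon_m=O\bigl((n+m)^{-\infty}\bigr).
\]
Hence $A_m\leq2A_0$ for large $n$, and $c_k(r^m)$ converges to a limit within $\ngl A_0$ of $c_k(r)$. The paths from two starting points stay a bounded distance apart, and $e^{-h_k}\|c\|$ grows at most polynomially along them. By Equation \eqref{increment}, they give the same limit $c_k^*$.

(ii) The bound $A_m\leq2A_0$ also holds, uniformly, along all rays of $\cC$. Starting these rays at a fixed large value of $n$ gives $\|c\|_r\leq n^{O(1)}e^h$. By Equation \eqref{increment}, the blocks $c_k$ with $k\in K_0$ then have increments $\ngl$. So they converge on $\cC$, with $c_k=c_k^*+\ngl$. For $l\in K_1$, sum Equation \eqref{increment} along lattice points near the segment from $\bar r/2$ to $\bar r$. The function $h_l-h$ decreases along this segment, by at least a constant times $n^\delta$ in total. Thus, for some $\gamma>0$,
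\[
e^{(h_l-h)(r)}|c_l(r)|\leq n^{O(1)}e^{-\gamma n^\delta}+\ngl .\qedhere
\]
\end{proof}

\begin{lemma}\label{constant}
In the ray case, and in the cone case after enlarging $\Delta$ and shrinking $\cC$, there is a constant vector $c^*$ such that
\[
Y=\Psi_0c^*+\ngl\max_{k:\,c_k^*\neq0}e^{h_k},
\]
where an empty maximum is zero.
\end{lemma}

\begin{proof}
In the ray case, $h_k-h_l$ is a combination of $n\log n$ and positive powers of $n$ on $\cC$. So the blocks are totally ordered by growth, with ties only when $h_k=h_l$ on $\cC$. Apply Lemma \ref{levinson}(i), with $v=\xi$, to the highest blocks. If all their limits vanish, delete them and repeat. Either all blocks are deleted, and $Y$ eventually vanishes, or Lemma \ref{levinson}(ii) applies with $c^*\neq0$.

In the cone case, the order of growth may change inside $\cC$, and we need more care. For each pair $k,l$, consider the functions $(\mu_k-\mu_l)\cdot(1,x)$ and $|\lambda_{k,j}|^2-|\lambda_{l,j}|^2$, and the real parts of the coefficients of $g_k-g_l$. For real $x$, on every branch, they are real analytic and semialgebraic. The points where one of them vanishes without vanishing identically nearby lie on an algebraic hypersurface, and we make $\Delta$ vanish there. By Equation \eqref{gradient}, each pair is now of one of three types.
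\begin{enumerate}
\item[(1)] $h_k=h_l$ for $x$ near $\xi'$.
\item[(2)] Up to exchanging $k$ and $l$, there is a $\delta>0$ such that $\partial_v(h_k-h_l)\geq n^{\delta-1}$ whenever $v$ and $r/n$ are near $\xi$ and $n$ is large.
\item[(3)] $h_k-h_l=\varphi+\re(g_k-g_l)$, where $\varphi$ is homogeneous of degree one, $\varphi(\xi)=0$, and $\nabla\varphi(\xi)\neq0$.
\end{enumerate}
In type (3), $\xi\cdot\nabla\varphi(\xi)=0$. So we can choose a unit vector $w$ with $w_1=0$ that is orthogonal to none of these gradients. Let $\cC$ be the cone over the ball of radius $\eta$, and put $v^\pm=\xi\pm\eta w$. By homogeneity, the Hessian of $\varphi$ at $\xi$ kills $\xi$. Hence, throughout $\cC$,
\[
\partial_{v^\pm}\varphi=\pm\eta\,w\cdot\nabla\varphi(\xi)+O(\eta^2).
\]
For small $\eta$ and large $n$, the functions $\partial_{v^+}h_k$ and $\partial_{v^-}h_k$ therefore define two total orderings of the blocks. Both have ties exactly at the pairs of type (1). They agree on type (2) and are opposite on type (3).

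Let $N$ be the size of the matrices $M_j$. They are invertible and satisfy $\tau_i(M_j)M_i=\tau_j(M_i)M_j$ on the far part of a slightly larger cone. That region is convex, so transport along lattice paths near $\cC$ is independent of the path. The system thus has an $N$-dimensional space of solutions near the far part of $\cC$.

Fix a class $K_0$ of tied blocks, and let $K_1$ consist of the blocks below $K_0$ in both orderings. Let $N_0$ and $N_1$ be their total sizes. Working down from the top, impose the linear conditions $c_k^*=0$ on the blocks above $K_0$ for $v^+$, and then on the remaining blocks above $K_0$ for $v^-$. This leaves a space of solutions of dimension at least $N_0+N_1$, all carried by $K_0\cup K_1$. Imposing the conditions for $K_0$ and then for $K_1$ would leave only the zero solution. So on this space the map $c\mapsto(c_k^*)_{k\in K_0}$ has a kernel of dimension at most $N_1$, and it is onto.

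By Lemma \ref{levinson}(ii), each column of $\Psi_0$ belonging to $K_0$ is within $\ngl e^h$ of the vector $Y$ of some solution. Doing this for every class gives a matrix of solutions $(I+\ngl)\Psi_0$. It is invertible, so every solution has the form $Y=(I+\ngl)\Psi_0c^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a) and (b)]
Insert Lemma \ref{constant} into the first line of Equation \eqref{approx}, and take the first entry. This gives $a_r\sim\sum_ke^{\Phi_k}y_k$, summed over the $k$ with $c_k^*\neq0$. Here $y_k=P_{1k}W_kn^{C_k}c_k^*$, and $P_{1k}$ is the $k$-th block of the first row of $P$. Inequality \eqref{sharp} holds because $E\leq n^{O(1)}|Y|\leq n^{O(1)}|\ba|$.

It remains to see that $y_k\neq0$. Consider the $\cA$-linear map on $M$ that sends the $k$-th block of $\bb$ to $e^{\Phi_k}W_kn^{C_k}c_k^*$ and the other blocks to zero. It is nonzero, it commutes with the shifts, and it sends $a$ to $e^{\Phi_k}y_k$. Since the shifts of $a$ span $M$, this image is nonzero.
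\end{proof}

\section{Analyzing Algebraic Singularities}\label{algebraic}

The algebra $\cD$ acts on the terms with a given phase, by Taylor expansion. Call a term a \emph{formal solution} if it is killed by every operator that kills $a$. The last paragraph shows that each term in our expansions is a nonzero formal solution. The \emph{degree} of a term is the largest real part of an exponent of $n$ in its amplitude.

Let $\tilde\xi$ be a direction near $\xi$ with rationally independent coordinates. Substituting $x=\tilde\xi'+u/n$ turns cone terms into ray terms. This substitution is $\cD$-linear, and it is injective because it records all Taylor coefficients at $\tilde\xi'$. It keeps $\mu$, evaluates $g$ at $\tilde\xi'$, and, when $\mu=0$, evaluates $p$ at $\tilde\xi'$. Such directions are dense, so it suffices to prove part (c) in the ray case.

\subsection{The Phases of a Fuchsian Series}

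We use standard facts on regular holonomic modules from \cite[Chapters 6 and 7]{HTT08}: the class is closed under subquotients and direct images, and analytification preserves regularity. If $F$ is Fuchsian, then $\cM$ is a subquotient of $\iota_*\mathcal E$, where $\mathcal E$ is a regular connection on the complement of $\cV$ and $\iota$ is the inclusion into $(\C^*)^d$. So $\cM$ is regular holonomic. This survives the reduction of Section \ref{coordinates}, because the restriction of $a$ to $\{r_d=0\}$ generates a subquotient of $\cM/r_d\cM$, which is a direct image under the projection that forgets $z_d$.

We also use a theorem of Kashiwara and Kawai \cite{KK80}; see also \cite{Lau15}. Let $f$ be a local section of a regular holonomic module on a complex manifold with coordinates $\zeta$. Near any point of $\{\zeta_1=0\}$ there is a relation
\begin{equation}\label{bfunction}
b(\zeta_1\partial_{\zeta_1})f=\zeta_1Qf .
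\end{equation}
Here $b$ is a nonzero polynomial, of degree $m$ say, and $Q$ is a polynomial of degree at most $m$ in $\zeta_1\partial_{\zeta_1},\partial_{\zeta_2},\dots,\partial_{\zeta_d}$, with holomorphic coefficients.

\begin{proof}[Proof of Theorem \ref{main}(c)]
Let $e^\Phi y$ be a nonzero formal solution in the ray case.

\emph{The vector $\mu$ is zero.} If not, let $\nu$ be the primitive integer vector that is a positive multiple of $\mu$. Choose monomial coordinates $\zeta$ on the torus with $\zeta_1\partial_{\zeta_1}=\nu\cdot r$, and take the direct image of $\cM$ on the affine variety $\C\times(\C^*)^{d-1}$. For a given $b$, Equation \eqref{bfunction} asserts membership in a coherent algebraic subsheaf, so by faithful flatness it holds on a Zariski neighborhood. It is trivial where $\zeta_1\neq0$, and it persists when $b$ is replaced by a multiple. Hence one $b$ works globally:
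\[
b(\nu\cdot r)\,a=\sum_{\nu\cdot s>0}c_s(r)\,\tau^{-s}a,
\]
with polynomials $c_s$ of degree at most $m$. Apply this relation to $e^\Phi y$. Since $\nu\cdot\xi\neq0$, the left side raises the degree by exactly $m$. Each $\tau^{-s}$ lowers it by $\mu\cdot s>0$, so the right side raises it by less. This is a contradiction.

\emph{The function $g$ is zero.} Now use the local coordinates
\begin{equation}\label{zeta}
\zeta_1=\sum_j\xi_j\log(z_j/p_j),\qquad \zeta_j=\log(z_j/p_j)\quad(j\geq2).
\end{equation}
On terms $p^{-r}e^gy$, let the following operators act on the factor $e^gy$:
\[
\partial_{\zeta_1}=n,\qquad\zeta_1=-\partial_n,\qquad\partial_{\zeta_j}=u_j,\qquad\zeta_j=-\partial_{u_j}\quad(j\geq2).
\]
Here $\zeta_1$ lowers the degree, and the other $\zeta_j$ act nilpotently on each coefficient. So power series in $\zeta$ act, without raising the degree. This gives an action of the analytic differential operators at $p$, which extends that of $\cD$ by Taylor's formula. A formal solution therefore satisfies every relation that $a$ satisfies in the analytic stalk of $\cM$ at $p$, including Equation \eqref{bfunction}. If $g$ had degree $c\in(0,1)$, then $\zeta_1\partial_{\zeta_1}$ would raise degrees by exactly $c$. The left side of Equation \eqref{bfunction} would raise the degree by $mc$, and the right side by at most $mc+c-1$. So $g=0$.

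\emph{The point $p$ is critical.} Let an operator of order $m$ kill $a$, and let $\chi(z,r)$ be its principal symbol. On the leading part of $y$, it acts as $n^m$ times the sum of $\chi(p,\xi)$ and an operator that lowers the degree in $u$. Hence $\chi(p,\xi)=0$. So the covector $\sum_j\xi_j\,\D z_j/z_j$ at $p$ lies in the characteristic variety of $\cM$, and therefore in that of $\iota_*\mathcal E$. By regularity, the de Rham complex of $\iota_*\mathcal E$ is the derived direct image of a local system \cite[Section 7.1]{HTT08}, which is constructible for our Whitney stratification. The characteristic variety is thus contained in the union of the conormal bundles of the strata, including the open stratum \cite[Sections 8.4 and 11.3]{KS90}. Since $\xi\neq0$, the point $p$ lies on $\cV$ and is critical.

\emph{The exponents are rational if $F$ is algebraic.} Consider the holonomic modules whose composition factors are direct summands of modules underlying pure Hodge modules. By Saito's theory \cite{Sai90}, this class contains the structure sheaf and is closed under subquotients, extensions, and direct images. Local sections of its members satisfy Equation \eqref{bfunction} with $b$ having only rational roots, if we drop the bound on the degree of $Q$. For algebraic $F$, we may take $\mathcal E$ to be the direct image of the structure sheaf under a finite cover. So $\cM$ belongs to this class, also after the reduction of Section \ref{coordinates}. The part of $p^{-r}y$ with exponents in one coset of $\frac1q\Z$ is itself a formal solution. If $\alpha$ is its leading exponent, the relation gives $b(-\alpha-1)=0$, because $\zeta_1Q$ lowers degrees when $g=0$. Hence $\alpha\in\Q$.
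\end{proof}

\subsection{The Contribution of a Smooth Point}

Let $p$ be a smooth nondegenerate critical point of $H$. Write $H(e^w)=G(w)(\psi(w')-w_1)$ near $p$, so that $G$ is a unit and equals $-z_1H_{z_1}$ on the zero set. Define
\begin{equation}\label{local}
J_p(r)=\frac{1}{(2\pi i)^d}\iint H(e^w)^{-\beta}\,e^{-r\cdot w}\,\D w_1\,\D w' .
\end{equation}
Here $w'$ runs over a small steepest descent disc for $e^{-\psi(w')-\xi'\cdot w'}$ centered at $\log p'$, and $v=w_1-\psi(w')$ runs over a short Hankel loop around the positive axis. On the boundary of this chain, the integrand is exponentially smaller than $|p(x)^{-r}|$ for $x$ near $\xi'$. By Watson's lemma and Hankel's formula $\frac1{2\pi i}\int(-v)^{-\beta}e^{-nv}\,\D v=n^{\beta-1}/\Gamma(\beta)$, the inner integral divided by $2\pi i$ has a complete expansion beginning with
\[
\frac{n^{\beta-1}}{\Gamma(\beta)}\,(-z_1H_{z_1})^{-\beta}\,e^{-n(\psi(w')+x\cdot w')} .
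\]
The saddle point method in $w'$, with $x$ as a parameter, now gives a cone term of the form in Equation \eqref{Ip}. This defines $I_p$.

\begin{proof}[Proof of Corollary \ref{smooth}]
By part (c), $p(x)$ is critical, so $\nabla\psi(\log p'(x))=-x$. Differentiating in $x$ shows that $\Hess\psi$ is invertible. An operator that kills $F$ kills every branch of $H^{-\beta}$. Integrating by parts, it therefore kills $J_p$ up to exponentially small boundary terms, and so $I_p$ is a formal solution. It remains to show that the formal solutions with exponential factor $p^{-r}$ span a space of dimension at most one. By the substitution at the start of this section, we may do so in the ray case.

In the coordinates of Equation \eqref{zeta}, $H=G\cdot(\phi(\zeta')-\zeta_1)$, where $\phi(0)=0$ and $\phi$ has a nondegenerate critical point at $0$. Write $\phi_j=\partial\phi/\partial\zeta_j$. By flatness, the analytic stalk of $\cM$ embeds in $\mathcal O_p[1/H]H^{-\beta}$. So if $p^{-r}y$ is a formal solution, then $y_0=G^\beta y$ satisfies the equations of $(\phi-\zeta_1)^{-\beta}$:
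\[
(u_j+n\phi_j)\,y_0=0\quad(j\geq2),\qquad-\partial_n(ny_0)-n\phi\,y_0+\beta y_0=0 .
\]
Let $y_*$ be the part of $y_0$ of highest degree. The first equations give $\phi_jy_*=0$. The $\phi_j$ generate the same ideal as $\zeta_2,\dots,\zeta_d$, so $y_*$ is independent of $u$. Next, write $\phi=\sum_j\omega_j\phi_j$ with $\omega_j=\frac12\zeta_j+O(|\zeta'|^2)$. Then $n\phi\,y_0=-\sum_j\omega_j(u_jy_0)$, whose part of highest degree is $\frac{d-1}{2}y_*$. The last equation now gives
\[
n\partial_ny_*=\Bigl(\beta-\frac{d+1}{2}\Bigr)y_* .
\]
Thus every nonzero $y_0$ begins with a constant multiple of $n^{\beta-(d+1)/2}$, and any two are proportional.
\end{proof}

\begin{proof}[Proof of Proposition \ref{minimal}]
Fix $z'$ with $|z_j|=\rho_j$, and compute $[z_1^n]H^{-\beta}$ by pushing the circle of integration slightly beyond $|z_1|=\rho_1$. If $z'$ stays away from all the points $p'$, no zero is met, and the result is exponentially smaller than $\rho_1^{-n}$. If $z'$ is near some $p'$, the zeroes met are the simple zeroes $e^{\psi(w')}$, and each contributes a Hankel loop. Up to an exponentially small error, $a_r$ is therefore the sum of the integrals in Equation \eqref{local}, now taken over $w'=\log p'+i\vartheta$ with $\vartheta$ real and with a smooth cutoff in $\vartheta$.

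Since $H$ has no zeroes with $|z_1|<\rho_1$ in the polydisc, $\re\psi\geq\log\rho_1$ on this domain. The stationary phase expansion holds at a nondegenerate critical point whenever the modulus of the exponential is maximal there \cite[Theorem 7.7.5]{Hor90}. We apply it with the factor $e^{-iu\cdot\vartheta}$ included in the amplitude. Its coefficients are given by the same formulae as in the saddle point method, with the stated choice of square root, so we obtain $I_p$.
\end{proof}

\section{Examples}\label{examples}

\subsection{An Irrational Degenerate Direction}

Let $H=1-z_1-z_2+2z_1z_2$. Its gradient does not vanish on $\cV$, and $e^\psi=(1-z_2)/(1-2z_2)$. This example can be checked directly, because
\[
[z^r]H^{-\beta}=\binom{n+\beta-1}{n}\frac1{2\pi}\int_{-\pi}^{\pi}(1-z_2)^{-\beta}e^{-n\psi}z_2^{-r_2}\,\D\vartheta,\qquad z_2=-2^{-1/2}e^{i\vartheta}.
\]
On this circle $|e^\psi|=2^{-1/2}$, and the critical point equation is $\xi_2(3+2\sqrt2\cos\vartheta)=1$.

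For $3-2\sqrt2<\xi_2<3+2\sqrt2$ there are two critical points. Their torus contains a whole circle of zeroes of $H$, so they are not strictly minimal and \cite{Gre18} does not apply. Stationary phase gives $I_p+I_{\bar p}$ for suitable branches, in agreement with Corollary \ref{smooth}.

At $\xi_2=3-2\sqrt2$, the two points merge at $\vartheta=0$, and the oscillating factor behaves like $\exp(in\sqrt2\,\xi_2^2\vartheta^3/3)$. For $r_2=\xi_2n+O(1)$, the leading term of the expansion in Theorem \ref{main}(a) is
\[
(-1)^{r_2}\,2^{(r_1+r_2)/2}\,\frac{\operatorname{Ai}(0)\,(1+2^{-1/2})^{-\beta}}{\Gamma(\beta)\,(\sqrt2\,\xi_2^2)^{1/3}}\;n^{\beta-4/3},
\]
where $\operatorname{Ai}$ is the Airy function. The exponent differs from the value $\beta-\frac32$ in nearby directions, and no rational ray exhibits it.

\subsection{The Form of the Theorem}

The coefficients of $1/(1-z_1z_2)$ are $1$ on the diagonal and $0$ elsewhere. In the direction $(1,1)$, different cosets therefore need different expansions. There is also no sharp expansion in any cone around this direction, so the polynomial $\Delta$ cannot be omitted.

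Outside the Fuchsian class, both extra parts of the phase occur. The series $e^{z_1+z_2}$ has $\mu=(-1,-1)$ by Stirling's formula. The coefficients of $\exp(1/(1-z_1-z_2))$ are $\binom{r_1+r_2}{r_1}[z^{r_1+r_2}]e^{1/(1-z)}$, and their cone expansion has $g=2\sqrt{r_1+r_2}$.

\section{Future Research}

The main question left open is the connection problem: which critical points appear, and with which constants? By analogy with the integer coefficients of \cite{BMP22}, we expect that the dominant $\kappa_p$ in Corollary \ref{smooth} lie in $\Z[e^{\pm2\pi i\beta}]$, but we have not proved this. It would also be useful to make Proposition \ref{normal} and the polynomial $\Delta$ effective. Together with the rapidly convergent limits of Lemma \ref{levinson}, this could lead to a numerical method for the constants.

A second question concerns directions near $\{\Delta=0\}$. Part (a) describes indices at bounded distance from an exceptional ray, and part (b) describes indices whose directions stay away from the exceptional set. In between, transition functions such as the Airy function appear. We do not know whether every such transition can be described by finitely many scalings with D-finite profiles.

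\end{document}
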